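\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}\newcommand{\fI}{\mathfrak{i}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rs}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inv}{inv}

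\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Nonvanishing of rational twists of Hecke characters]{Nonvanishing of $L$-functions of rational twists of Hecke characters on cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any odd prime. Given finitely many self-dual Hecke characters on $\bQ(\zeta_p)$ with smallest infinity type and root number $+1$, we show that their twists by the $p$-th power residue symbol of $d$ all have nonzero central value, for $\gg X/\log X$ rational integers $d\le X$. No condition is imposed at any finite place. The proof combines a deformation of a theta series on $U(2,1)$ with a variant of Smith's method for Selmer groups. It follows that every Fermat quotient of prime degree, and every curve $y^2=x^p+A$, has infinitely many twists over $\bQ$ of analytic rank zero.
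\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, let $K=\bQ(\zeta_p)$, and let $F$ be the maximal real subfield of $K$. We call a unitary Hecke character $\chi$ on $K$ \emph{admissible} if its restriction to $\bA_F^\times$ is the quadratic character $\epsilon_{K/F}$ and each of its infinite components is $(z/|z|)^{\pm1}$. Yang \cite{Yan} expressed the central value $L(\half,\chi)$ through a theta lifting, and Stoll--Yang \cite{SY} applied his formula to the curves $y^2=x^5+A$.

Following this approach, Jeong, Kwon and Park \cite[Theorem 1.1]{JKP} state that the central value, which they write as $L(1,\chi)$, is nonzero for every admissible $\chi$ of root number $+1$ that satisfies four local conditions. These are a sign condition at infinity, a splitting condition on the conductor, tame ramification at $p$, and a condition on Weil indices above $2$. They deduce that the Fermat quotients have infinitely many rational twists of analytic rank zero if the primes above $2$ split in $K/F$.

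That theorem is not correct as stated. Proposition \ref{prop:counter} gives a counterexample inside the family of twists used in \cite{JKP}. So some twists have to be excluded, and the application needs a different proof. We show that many rational twists do have nonzero central value, without any of the four conditions and for any number of characters at once. For $d\in\bQ^\times$, let $\psi_d(g)=g(d^{1/p})/d^{1/p}$ be the Kummer character of $G_K$, which we also view as a Hecke character.

\begin{theorem}\label{main:main}
Let $p$ be an odd prime, let $\chi_1,\dots,\chi_k$ be admissible Hecke characters on $K$ with root number $+1$, and let $e_1,\dots,e_k$ be integers prime to $p$. As $X\to\infty$, there are $\gg X/\log X$ squarefree positive integers $d\le X$ such that
\[
L(\half,\chi_j\psi_d^{e_j})\neq0\qquad\text{for all } j=1,\dots,k.
\]
One may require that all prime factors of $d$ split completely in $K$, and that $d$ be a $p$-th power in $\bQ_v$ for all $v$ in a given finite set of primes.
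\end{theorem}

For a single character the root number plays no role.

\begin{corollary}\label{main:single}
For every admissible $\chi$ and every $e$ prime to $p$, there are $\gg X/\log X$ squarefree positive integers $d\le X$ with $L(\half,\chi\psi_d^e)\neq0$.
\end{corollary}

Our first application is to the twisted Fermat curve $x^p+y^p=d$. Its Jacobian is isogenous to a product of Jacobians $J_{r,s,t}^{(d)}$ of the curves
\[
y^p=x^r(d-x)^s,\qquad r,s,t>0,\quad r+s+t=p.
\]

\begin{theorem}\label{main:Fermat}
Let $p$ be any odd prime.
\begin{enumerate}
\item For each $(r,s,t)$, there are $\gg X/\log X$ squarefree $0<d\le X$ such that $L(1,J_{r,s,t}^{(d)})\ne0$ and $J_{r,s,t}^{(d)}(\bQ)$ is finite.
\item For each $d_1\in\bQ^\times$, there are $\gg X/\log X$ squarefree $0<d\le X$ with the following property. For all $(r,s,t)$, the Jacobians $J_{r,s,t}^{(d_1d)}$ and $J_{r,s,t}^{(d_1)}$ have the same root number, and $L(1,J_{r,s,t}^{(d_1d)})\neq0$ whenever it is $+1$.
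\end{enumerate}
\end{theorem}

This proves the statements of \cite[Theorem 1.2, Corollary 5.5]{JKP} and extends them to all $p$. The second application concerns hyperelliptic curves, which are studied in \cite{SY} for $p=5$ and in \cite{JKP} for $p=11$.

\begin{theorem}\label{main:hyper}
For any odd prime $p$ and any $A\in\bQ^\times$, there are $\gg X/\log X$ squarefree $0<d\le X$ such that the Jacobian of $y^2=x^p+Ad^2$ has analytic rank zero and Mordell--Weil rank zero over $\bQ$.
\end{theorem}

The closest earlier result is due to Diaconu and Tian \cite[Theorem 3.1]{DT}. For a single character they find infinitely many $d\in F^\times/F^{\times p}$ with nonzero twisted central value, by averaging over $d\in F$. This gives rational $d$ only when $p=3$. The rational twists form a much thinner family, since the conductor has norm about $d^{p-1}$. Burungale, He, Tian and Ye \cite{BHTY} prove nonvanishing in anticyclotomic towers, where the order of the twist tends to infinity. Kriz and Nordentoft \cite{KN} treat fixed order twists of modular forms by means of primes whose Euler factor is a $p$-adic unit. The Jacobians $J_{r,s,t}^{(d)}$ have no such prime of good reduction, because they have a rational point of order $p$.

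One expects nonvanishing for a set of density one among the twists of root number $+1$. We do not prove this.

\section{Notations and an Outline of the Proof}\label{sec:sketch}

Put $\zeta=\zeta_p$, and let $\fp$ and $\fP$ be the primes of $F$ and $K$ above $p$. We fix an isomorphism $\bC\cong\overline{\bQ}_p$ and a sufficiently large finite extension $E/\bQ_p$. Let $\varepsilon$ be the cyclotomic character, of Hodge--Tate weight $1$, and let $\omega$ be its reduction modulo $p$. Then
\begin{equation}\label{eqn:equiv}
\psi_d(\gamma g\gamma^{-1})=\psi_d(g)^{\omega(\gamma)}\qquad(\gamma\in G_\bQ).
\end{equation}
Hence $\psi_d$ is trivial on $\bA_F^\times$, and twisting by it preserves admissibility.

The reciprocity map sends uniformizers to geometric Frobenius elements. A Hecke character $\xi$ with $\xi_\infty=\prod_\tau\tau^{k_\tau}$, where $\tau$ runs over the embeddings of $K$, gives a Galois character $\rho_\xi$ whose restriction to $K_\fP^\times$ is $\xi_\fP\prod_\tau\tau^{k_\tau}$. For an admissible $\chi$, let $W(\chi)$ be the root number and put
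\[
\widehat\chi=\rho_{\chi|\cdot|^{1/2}},\qquad r(\chi)=\dim_E H^1_f(K,\widehat\chi).
\]
Complex conjugation $c$ carries $\widehat\chi$ to $\widehat\chi^{-1}\varepsilon$. Since $\widehat\chi$ is pure of weight $-1$, we have $H^1(K_w,\widehat\chi)=0$ for all $w\nmid p$.

We will prove the following two theorems.

\begin{theorem}\label{thm:converse}
If $\chi$ is admissible, $W(\chi)=1$ and $L(\half,\chi)=0$, then $r(\chi)>0$.
\end{theorem}

\begin{theorem}\label{thm:Selmer}
Let $\chi_1,\dots,\chi_k$ be admissible, let $e_1,\dots,e_k$ be prime to $p$, and let $S_0$ be a finite set of primes. There are $\gg X/\log X$ squarefree products $d\le X$ of primes $\equiv1\pmod p$ such that $d\in\bQ_v^{\times p}$ for $v\in S_0$ and $r(\chi_j\psi_d^{e_j})\le1$ for all $j$.
\end{theorem}

Theorem \ref{thm:converse} is proved in Section \ref{sec:converse}. The vanishing of the central value makes a certain theta series on $U(2,1)$ cuspidal, and a deformation of it produces a Selmer class. This strategy is due to Bella\"iche--Chenevier \cite{BC04} and Skinner--Urban \cite{SU}. Hernandez \cite{Her} carried it out on $U(2,1)$ for imaginary quadratic fields, and for those fields see also \cite{BT}. Here we have to allow a ramified prime and a base field with units of infinite order.

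Theorem \ref{thm:Selmer} is proved in Sections \ref{sec:matrix} and \ref{sec:lower}. We start from a twist of minimal Selmer rank and describe the Selmer groups of further twists by matrices of bounded size. If the rank were at least two, a certain combination of entries would be highly divisible for many twists, and we choose primes for which it is not. The idea of varying several primes in a grid and controlling the highest order term by a Frobenius element is due to Smith \cite{Smi}. We do not use his theorems.

We also need the $p$-parity conjecture for Hilbert newforms of parallel weight two and trivial central character, whose proof for $p>2$ was completed by Nekov\'a\v r. For the automorphic induction of $\chi$ to $F$, it reads as follows.

\begin{theorem}[\cite{Nek}]\label{thm:parity}
For every admissible $\chi$, we have $(-1)^{r(\chi)}=W(\chi)$.
\end{theorem}

\begin{lemma}\label{lem:sign}
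Let $\chi$ be admissible, let $p\nmid e$, and let $d$ be a $p$-th power locally at $p$ and at the primes below the conductor of $\chi$. If $d$ is a product of primes $\equiv1\pmod p$, then $W(\chi\psi_d^e)=W(\chi)$. If $d$ is a prime inert in $K/\bQ$, then $W(\chi\psi_d^e)=-W(\chi)$.
\end{lemma}
\begin{proof}
Compute the local root numbers with an additive character of $\bA_K/K$ trivial on $\bA_F$. A place of $F$ that splits in $K$ contributes $1$. At a nonsplit place not dividing $d$, the local component of $\psi_d$ is trivial. At an inert place, an admissible character is the unramified quadratic character times a character trivial on $F_v^\times$. By \cite{FQ}, it contributes $(-1)^{a+n}$, where $a$ is its conductor exponent and $n$ depends only on the additive character. In the second case $a$ changes from $0$ to $1$ at exactly one place.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:main} and Corollary \ref{main:single}]
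Let $S_0$ contain $p$, the given primes, and the primes below the conductors. For $d$ as in Theorem \ref{thm:Selmer}, all $\chi_j\psi_d^{e_j}$ have root number $+1$. So $r(\chi_j\psi_d^{e_j})=0$ by Theorem \ref{thm:parity}, and the central values are nonzero by Theorem \ref{thm:converse}.

Suppose that $W(\chi)=-1$. Choose a prime $q$ which has order $p-1$ modulo $p^2$ and is $1$ modulo the primes other than $p$ below the conductor of $\chi$. Then $W(\chi\psi_q^e)=1$ by Lemma \ref{lem:sign}, and we apply the theorem to $\chi\psi_q^e$.
\end{proof}

\section{Central zeros and Selmer groups}\label{sec:converse}

In this section $W(\chi)=1$ and $L(\half,\chi)=0$. Let $\Sigma$ be the CM type for which $\chi_\infty=\prod_{\tau\in\Sigma}\tau/|\tau|$.

\subsection{A cusp form of weight one}
Let $G/F$ be the unitary group of $V=K^3$ with the form $x_1\bar y_3+x_2\bar y_2+x_3\bar y_1$. Let $B=TN$ be its upper triangular subgroup, and write $t(\alpha,\beta)=\mathrm{diag}(\alpha,\beta,\bar\alpha^{-1})\in T$. Parabolic induction and Jacquet modules are normalized. The base change of a local or global character $\theta$ of $T$ is the triple
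\[
\theta_1(\alpha)=\theta(t(\alpha,1)),\qquad \theta_2(\alpha)=\theta(t(1,\alpha/\bar\alpha)),\qquad \theta_3(\alpha)=\theta_1(\bar\alpha)^{-1}.
\]
Let $\xi$ be the character with $(\xi_1,\xi_2,\xi_3)=(\chi^{-1}|\cdot|^{-1/2},\,1,\,\chi^{-1}|\cdot|^{1/2})$, and let $\Pi_v$ be the Langlands subrepresentation of the induction of $\xi_v$. By Rogawski's multiplicity formula \cite{Rog92}, $\Pi=\bigotimes_v\Pi_v$ occurs in the discrete spectrum if and only if $W(\chi)=1$. The constant term of the Eisenstein series attached to $\chi^{-1}|\cdot|^s$ is governed by the quotient of completed $L$-functions
\[
\frac{L(s,\chi^{-1})\,\zeta_F(2s)}{L(s+1,\chi^{-1})\,\zeta_F(2s+1)}.
\]
It has no pole at $s=\half$, because $L(\half,\chi^{-1})=L(\half,\chi)=0$. So $\Pi$ is not residual, and hence it is cuspidal.

For a small level $U$, let $X_U$ be the minimal compactification of the Shimura variety of $G$, whose domain is the product over $\tau\in\Sigma$ of the sets of negative lines in $V_\tau=V\otimes_{K,\tau}\bC$. It is a union of components of a compactified PEL variety, so it maps to a compactified Siegel variety. Let $\cL_\tau$ be the tautological line bundles and $\cL=\bigotimes_{\tau\in\Sigma}\cL_\tau$. The determinant of the Hodge bundle is $\Omega=\bigotimes_{\tau\in\Sigma}\cL_\tau^2\otimes(\det V_\tau)^{-1}$. For $h\ge0$, let $\cC_h$ be the space of sections of $\cL\otimes\Omega^h$ vanishing at the cusps.

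For a negative vector $v_0\in V_\tau$, the function $g\mapsto(gv_0)_3^{-1-2h}\det(g)^h$ is a holomorphic vector of this weight. It lies in the induction of $t(\alpha,\beta)\mapsto\alpha^{h-1}\beta^h\bar\alpha^h$, and it generates the holomorphic module of scalar weight $1+2h>0$, which is irreducible. Therefore the forms in $\cC_h$ have infinitesimal character $(h,h-1,-h)$ at each $\tau\in\Sigma$. For $h=0$ the inducing character is $\xi_\tau$, so $\Pi$ contributes to $\cC_0$.

Let $\mathcal S\ni\fp$ be a large finite set of primes of $F$. We take $U_v$ hyperspecial for $v\notin\mathcal S$, and small with an Iwahori factorization for $v\in\mathcal S$. For $v\in\mathcal S$ and $t\in T(F_v)$ with $tN_0t^{-1}\subset N_0:=N(F_v)\cap U_v$, put $[t]=\sum_{n\in N_0/tN_0t^{-1}}nt$. These operators commute. By \cite[\S4]{Cas}, their systems of nonzero eigenvalues on the $U_v$-invariants of an admissible representation are the characters $\theta\delta_B^{-1/2}$, where $\theta$ occurs in the Jacquet module and is trivial on $T(F_v)\cap U_v$. Thus $\Pi$ contains an eigenform $\phi\in\cC_0$ corresponding to $(\xi_v)_{v\in\mathcal S}$.

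\subsection{A family through the cusp form}

\begin{proposition}\label{prop:family}
There exist an integral affinoid curve $Z$, distinct points $z_0,z_1,\dots$ on $Z$, integers $h_i\to\infty$, cuspidal representations $\Pi_i$ contributing to $\cC_{h_i}$, and characters $\theta^{(i)}_v$ in the Jacquet modules of $\Pi_{i,v}$ for $v\in\mathcal S$ and $i\ge1$, with the following properties.
\begin{enumerate}
\item For each Hecke operator outside $\mathcal S$, its eigenvalues on $\Pi$ and $\Pi_i$ are the values at $z_0$ and $z_i$ of a function on $Z$. These functions lie in a compact subring of $\cO(Z)$.
\item For $v\ne\fp$, the characters $\theta_v^{(i)}$ converge $p$-adically to $\xi_v$ at every point.
\item There is a continuous $\delta:K_\fP^\times\to\cO(Z)^\times$ with $\delta_{z_0}=\xi_{1,\fP}$ and $\delta_{z_i}=\theta^{(i)}_{1,\fP}\Nm_{K_\fP/\bQ_p}^{h_i}$.
\end{enumerate}
\end{proposition}
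\begin{proof}
We follow Coleman's construction \cite{Col}, with Scholze's substitute for the Hasse invariant. Let $X_\infty$ be the limit of the $X_U$ over $U_\fp$. The Hodge--Tate map \cite[Theorem 4.1.1]{Sch} makes $\cL_\tau$ a quotient of $V_\tau$ over $X_\infty$. It is equivariant for $G(F_\fp)$ and invariant under the Hecke action away from $p$. The standard basis gives sections $e_{\tau,1},e_{\tau,2},e_{\tau,3}$ of $\cL_\tau$ and a map $\pi_{\rm HT}:X_\infty\to\prod_{\tau\in\Sigma}\mathbb P^2$. Let $D(r)$ be the polydisc defined by $|e_{\tau,1}/e_{\tau,3}|\le r$ and $|e_{\tau,2}/e_{\tau,3}|\le r$. Above it, $\Omega$ is trivialized by
\[
s=\bigotimes_{\tau\in\Sigma}e_{\tau,3}^2\otimes(e_{\tau,1}\wedge e_{\tau,2}\wedge e_{\tau,3})^{-1}.
\]
The element $t(\alpha,1)\in T(F_\fp)$ multiplies the two coordinates by $\tau(\alpha\bar\alpha)$ and $\tau(\bar\alpha)$, and it multiplies $s$ by $\Nm(\alpha)^{-1}$.

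In the proof of \cite[Theorem 4.3.1]{Sch}, each Pl\"ucker coordinate $s_J$ is shown to descend modulo $p$ to a section of an ample line bundle on a formal model of a Siegel variety of finite level. By ampleness, a power of this section lifts. So there is a classical Siegel form $H$ of some weight $m>0$ with $|H/s_J^m-1|\le|p|$ wherever $s_J$ is a largest Pl\"ucker coordinate. Choose $J$ so that this holds at the centre of $D(r)$. For small $r$, the function $s_J/s$ is a constant times $1+O(p)$ on $D(r)$. After rescaling $H$, we get
\begin{equation}\label{eqn:Hasse}
|H/s^m-1|\le|p|\qquad\text{on }\pi_{\rm HT}^{-1}(D(r)).
\end{equation}
Now take $U_\fp$ so small that it fixes $H$, preserves $D(r)$ and $D(r/|p|)$, and changes $s$ only by factors $1+O(p)$. The two polydiscs define quasi-compact opens $X(r)$ and $X(r/|p|)$ of the proper space $X_U$, and the second contains the closure of the first. By approximation we may assume that these opens, $H$ and $\phi$ are defined over $E$.

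The open $X(r)$ meets every component of $X_U$. Indeed, the elements of determinant one in $G(F_\fp)$ preserve the components. They move any point into the locus $\prod_\tau e_{\tau,3}\ne0$, and a power of $t(p,1)$ then moves it into $D(r)$. Hence $\phi$ is a nonzero element of the Banach space $\mathcal B$ of sections of $\cL$ on $X(r)$ vanishing at the cusps.

Consider the Hecke operators outside $\mathcal S$, the operators $[t]$ at $v\ne\fp$, and the operators $\Nm(\alpha)^{m\kappa}[t(\alpha,1)]$ for $0\neq\alpha\in\cO_{K_\fP}$, acting on the sections of $\cL\otimes\Omega^{m\kappa}$ over $X(r)$. Division by $H^\kappa$ turns each of them into an operator on $\mathcal B$ of the form $f\mapsto\sum_g u_g^\kappa\cdot gf$. Here $u_g=gH/H$ away from $p$, and $u_g=\Nm(\alpha)^m\,gH/H$ at $\fp$. By \eqref{eqn:Hasse}, $|u_g-1|\le|p|$. So these commuting operators are analytic in $\kappa$ on the closed unit disc. Those outside $\mathcal S$ have norm at most one. The operator for $\alpha=p$ is compact, since it factors through the restriction from $X(r/|p|)$ to $X(r)$.

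By Riesz theory \cite{Col,Buz}, over a small disc $\mathcal W$ around $0$ there is a Hecke equivariant projection of $\mathcal B\widehat\otimes\cO(\mathcal W)$ onto a finite projective module $\mathcal P$, whose fibre at $0$ is the generalized eigenspace of $\phi$. The spectrum of the Hecke algebra of $\mathcal P$ is finite over $\mathcal W$. It has a single point $z_0$ above $0$, and every component passes through $z_0$. The projection of $\phi\otimes1$ is nonzero at $0$, hence at $\kappa=p^i$ for large $i$. There it is the projection of the classical cusp form $\phi H^{p^i}$. So some point $z_i$ above $p^i$ is a system of eigenvalues occurring in $\cC_{mp^i}$, and $z_i\to z_0$.

Let $Z$ be a reduced component containing infinitely many $z_i$, and pass to these points. Shrinking $\mathcal W$ once more puts the power-bounded Hecke eigenvalues in a compact subring, which gives (1). For large $i$ the eigenvalues of the $[t]$ at $z_i$ are nonzero, and their description above gives (2) and (3).
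\end{proof}

Let $\mathbf D$ denote the $(\varphi,\Gamma)$-module at $\fP$ over the Robba ring $\cR$. We use two results of \cite[\S\S4.4, 6.2]{KPX}. First, $\dim H^0$ is upper semicontinuous in an affinoid family. Second, $\Hom(\cR(\eta),\cR(\eta'))\ne0$ if and only if $\eta/\eta'=\prod_\tau\tau^{n_\tau}$ with all $n_\tau\ge0$.

\begin{lemma}\label{lem:Galois}
For large $i$, there is a semisimple three-dimensional representation $\rho_i$ of $G_K$ attached to $\Pi_i$, which is de Rham and pure of weight $0$. Its inertia groups away from $p$ have finite image, and $\Hom(\cR(\delta_{z_i}),\mathbf D(\rho_i))\ne0$.
\end{lemma}
\begin{proof}
We drop $i$ from the notation for $\theta$. By (3), the values of $\theta_{1,\fP},\theta_{2,\fP},\theta_{3,\fP}$ at $p$ have valuations $-(p-1)h_i+O(1)$, $0$ and $(p-1)h_i+O(1)$. So no two of these characters have ratio $|\cdot|$, and $\Pi_i$ does not lie in a nontempered $A$-packet. By \cite[Chapter 13]{Rog90}, its base change is a regular algebraic isobaric sum of unitary conjugate self-dual cuspidal representations. It is tempered, and $\rho_i$ exists and satisfies local-global compatibility at all places, including monodromy \cite{Car12,Car14}. In particular, at $w\mid v\in\mathcal S$ the semisimplified Weil--Deligne representation is $\theta_{1,w}\oplus\theta_{2,w}\oplus\theta_{3,w}$.

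At $\fP$ the monodromy is zero. So $\theta_{1,\fP}$ gives a submodule $\cR(\theta_{1,\fP}\prod\tau^{k_\tau})$ of $\mathbf D(\rho_i)$, where $k_\tau$ is a Hodge--Tate weight at $\tau$. The weights are $\pm(h_i,h_i-1,-h_i)$, so $k_\tau\le h_i$. Hence this submodule contains $\cR(\delta_{z_i})$.

Suppose that the monodromy at some $w\nmid p$ is nonzero. Then two of the three characters have ratio $|\cdot|$. By (2), for large $i$ the only possibility is $\theta_{3,w}/\theta_{1,w}=|\cdot|$. Purity then shows that the complex absolute value of $\theta_v$ is $\delta_B^{-1/4}$. By Casselman's criterion, such a character cannot occur in the Jacquet module of a tempered representation.
\end{proof}

\subsection{Proof of Theorem \ref{thm:converse}}
By (1) and \cite[Proposition 7.1.1]{Che}, the traces of the $\rho_i$ interpolate to a continuous pseudocharacter over $Z$. At $z_0$ it is the sum of the distinct characters $\rho_{\xi_1},\rho_{\xi_2},\rho_{\xi_3}$. Replace $Z$ by a connected normal finite cover and lift the points $z_i$. By \cite[Lemma 7.8.11]{BC09}, the pseudocharacter is then the trace of a direct sum of continuous representations on locally free $\cO(Z)$-modules, each generically absolutely irreducible. For almost all $i$, the fibres of the summands at $z_i$ are irreducible and their sum is $\rho_i$. So one summand $M$ satisfies $\Hom(\cR(\delta_{z_i}),\mathbf D(M_{z_i}))\neq0$ for infinitely many $i$. By semicontinuity,
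\begin{equation}\label{eqn:period}
\Hom(\cR(\delta_{z_0}),\mathbf D(M_{z_0}))\neq0,
\end{equation}
and this remains true if we change the lattice $M$ at $z_0$.

After a twist by $\rho_{\xi_1}^{-1}$, the three characters become $1,\widehat\chi,\varepsilon$, and $\delta_{z_0}$ becomes $x_\Sigma=\prod_{\tau\in\Sigma}\tau$. The module $\cR(x_\Sigma)$ has no nonzero map to $\mathbf D(\widehat\chi)$ or to $\mathbf D(\varepsilon)$. Its nonzero maps to $\cR$ have image $t_\Sigma\cR$, where $t_\Sigma$ is the factor of Fontaine's $t$ belonging to $\Sigma$. Thus $\rho_{\xi_1}$ is a constituent of $M_{z_0}$.

Moreover, $M$ has rank at least two. Otherwise its Sen weights would satisfy $k_\tau+k_{\bar\tau}=0$ at almost all $z_i$ by purity, and hence at $z_0$. But this sum is $-1$ for $\rho_{\xi_1}$.

As in Ribet's lemma, choose the lattice so that $\rho_{\xi_1}$ is the only irreducible quotient of $M_{z_0}$. To do so, lift the projector onto $\rho_{\xi_1}$ to an idempotent over the completed local ring, and take the lattice generated by its image. After the twist, $M_{z_0}$ then has a nonsplit quotient
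\[
0\to E(\eta)\to\cE\to E\to0,\qquad \eta\in\{\widehat\chi,\varepsilon\}.
\]
By \eqref{eqn:period}, the submodule $t_\Sigma\cR$ of $\cR$ lifts to $\mathbf D(\cE)$. Inverting $t_\Sigma$, we obtain a lift of $1$ to $D_{\rm cris}(\cE)^{\varphi=1}$ whose $\tau$-component lies in $\mathrm{Fil}^0$ for all $\tau\notin\Sigma$. Therefore the class of $\cE$ lies in $H^1_f(K_\fP,\eta)$, and its Bloch--Kato logarithm vanishes at all $\tau\notin\Sigma$. If $\eta=\widehat\chi$, we are done.

Suppose that $\eta=\varepsilon$. Let $w\nmid p$. The characters $\theta_v^{(i)}$ are trivial on $T(F_v)\cap U_v$, so by Lemma \ref{lem:Galois} a fixed open subgroup of the inertia group at $w$ acts trivially on $\rho_i$ for large $i$. It then acts trivially on $M$ and on $\cE$. By Kummer theory, the class of $\cE$ is a nonzero element $u$ of $\cO_K^\times\otimes E=\cO_F^\times\otimes E$. Since $\log_\tau u=\log_{\bar\tau}u$, all its $p$-adic logarithms vanish. This contradicts Leopoldt's conjecture for the abelian field $F$, proved by Brumer \cite{Bru}. \qed

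\section{Selmer groups of rational twists}\label{sec:matrix}

We turn to Theorem \ref{thm:Selmer}. The notation introduced in Section \ref{sec:converse} is no longer in force. Let $\cO$ be the ring of integers of $E$, with uniformizer $\varpi$ and residue field $\bF$, and put $\pi=\zeta-1\in\cO$. We may assume that $S_0$ contains $p$ and the primes below the conductors of the $\chi_j$.

\subsection{A twist of minimal rank}
Let $L\supset K$ be the smallest Galois extension of $\bQ$ such that $\widehat\chi_j\equiv1\pmod{\pi^2}$ on $G_L$ for all $j$. Put $\Gamma=\Gal(L/\bQ)$. The subgroup $A=\Gal(L/K)$ is abelian.

Let $\cD$ be the set of squarefree products $d$ of primes $\equiv1\pmod p$ such that $d\in\bQ_v^{\times p}$ for $v\in S_0$ and every element of $A$ is the Frobenius of a prime of $K$ dividing $d$. It is nonempty: for each element of $A$, take $p$ suitable primes with the same class in $\prod_{v\in S_0}\bQ_v^\times/\bQ_v^{\times p}$.

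Write $r_j(d)=r(\chi_j\psi_d^{e_j})$. Fix $d_0\in\cD$ \emph{minimizing} $\sum_jr_j(d)$, and put $\vartheta_j=\widehat\chi_j\psi_{d_0}^{e_j}$. Fix a finite set $S\supset S_0$ of primes containing those dividing $d_0$, such that $\cO_{L,S}$ is a principal ideal domain.

\subsection{Homogeneous sets of primes}
For a finite set $Q$ of primes outside $S$, let $\cM_Q$ be the Galois group over $L$ of the maximal abelian extension of exponent $p$ unramified outside $S\cup Q$. Put $\cM=\cM_\emptyset$ and $L_S=\prod_{v\in S}L\otimes\bQ_v$. Kummer theory and class field theory give
\begin{equation}\label{eqn:CFT}
\cM_Q=\Hom(\cO_{L,S\cup Q}^\times,\mu_p)\cong\Bigl(\bigl(L_S^\times\times\prod_{\mathfrak l\mid Q}\cO_{L_{\mathfrak l}}^\times\bigr)\big/\cO_{L,S}^\times\Bigr)\otimes\bF_p.
\end{equation}
We normalize the second map so that the Frobenius of a prime $(\alpha)$ not above $Q$ is the class of $\alpha$. A \emph{type} is an element $\nu\in\cM$ with $\psi_{d_0}(\nu)=\zeta$. Types exist because $\psi_{d_0}$ is ramified outside $S_0$.

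Suppose that the primes of $Q$ split completely in $L$ and are divided into at most three classes. We call $Q$ \emph{homogeneous} if we have chosen a Frobenius element $\sigma_\ell\in G_L$ above each $\ell\in Q$ so that, for $\ell,\ell'$ in the same class:
\begin{itemize}
\item[(H1)] $\sigma_\ell$ and $\sigma_{\ell'}$ have the same image in $\cM_Q$, and their image in $\cM$ is a type;
\item[(H2)] $\psi_{\ell/\ell'}(\sigma_{\ell''})=1$ for all $\ell''\in Q$, and $\ell/\ell'\in\bQ_v^{\times p}$ for all $v\in S$.
\end{itemize}

Such sets are constructed as follows. A \emph{prime element} is a generator $\alpha$ of a prime of $\cO_{L,S}$ above a completely split prime $\ell$. We use the $p$-th power residue symbol, with the convention $\rs{\alpha}{\alpha}=1$. The \emph{colour} of $\alpha$ consists of the symbols $\rs{\alpha}{\gamma\alpha}$ for $\gamma\in\Gamma$ and the class of the rational $S$-unit $\ell/\Nm_{L/\bQ}\alpha$ modulo $p$-th powers. The number $c_0$ of possible colours is finite.

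Assign a type to each class, and lift it to $y\in L_S^\times/L_S^{\times p}$. We choose prime elements one at a time, above distinct rational primes, and finish one class before starting the next. A new element $\alpha$ must have the image $y$ of its class and satisfy, for all $\gamma\in\Gamma$,
\begin{equation}\label{eqn:rule}
\rs{\alpha}{\gamma\alpha'}=
\begin{cases}
\rs{\alpha'}{\gamma\alpha'}&\text{if $\alpha'$ is an earlier element of the same class,}\\
1&\text{if $\alpha'$ belongs to an earlier class.}
\end{cases}
\end{equation}
If $Q$ is the set of earlier primes, these conditions single out an element of $\cM_Q$ by \eqref{eqn:CFT}. Every new completely split prime with this Frobenius has a generator satisfying them.

\begin{lemma}\label{lem:homog}
If we keep only the elements of one colour in each class, the resulting set of primes is homogeneous.
\end{lemma}
\begin{proof}
We claim that $\rs{\alpha}{\gamma\alpha'}$ depends only on $\gamma$ and the classes of $\alpha$ and $\alpha'$. By the reciprocity law, $\rs{\beta}{\beta'}\rs{\beta'}{\beta}^{-1}$ is a product $h(\beta,\beta')$ of Hilbert symbols above $S$, so it depends only on the images of $\beta,\beta'$ in $L_S^\times/L_S^{\times p}$. This formula also holds for $\beta=\beta'$, since $p$ is odd. Now the claim follows from \eqref{eqn:rule}, except when $\alpha$ precedes $\alpha'$ in the same class. In that case, applying $\gamma$ to \eqref{eqn:rule} for $\gamma^{-1}$ gives $\rs{\gamma\alpha'}{\alpha}=\rs{\gamma\alpha}{\alpha}$, and so
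\[
\rs{\alpha}{\gamma\alpha'}=h(\alpha,\gamma\alpha')\rs{\gamma\alpha'}{\alpha}=h(\alpha,\gamma\alpha)\rs{\gamma\alpha}{\alpha}=\rs{\alpha}{\gamma\alpha}.
\]
This proves the claim. For an $S$-unit $u$, the symbol $\rs{u}{\alpha}=h(u,\alpha)$ depends only on $u$ and the class of $\alpha$. Let $\sigma_\ell$ be a Frobenius element above $\alpha$ that fixes $\alpha^{1/p}$. The $S$-units and the conjugates of our prime elements generate $\cO_{L,S\cup Q}^\times$, so (H1) holds. Writing $\ell=(\ell/\Nm\alpha)\prod_\gamma\gamma\alpha$ gives (H2).
\end{proof}

\subsection{Selmer groups as kernels}
Let $Q$ be homogeneous. A subset $x\subset Q$ is \emph{balanced} if the number of its elements in each class is divisible by $p$. Put $\psi_x=\prod_{\ell\in x}\psi_\ell$ and $d_x=d_0\prod_{\ell\in x}\ell$. If $x$ is balanced, (H2) shows that $d_x\in\cD$, and that $\psi_x$ is trivial on all $\sigma_\ell$ and on the decomposition groups above $S$.

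Let $\Delta\ni1$ be a set of representatives for $G_\bQ/G_K$. At the place used for $\sigma_\ell$, choose an inertia element $\iota_\ell$ with $\psi_\ell(\iota_\ell)=\zeta$. We index the primes of $K$ above $Q$ by pairs $w=(\ell,\delta)\in Q\times\Delta$, and put $\sigma_w=\delta\sigma_\ell\delta^{-1}$ and $\iota_w=\delta\iota_\ell\delta^{-1}$.

Fix $j$ and omit it from the notation. By \eqref{eqn:equiv}, $\vartheta(\sigma_w)\equiv\zeta^{e\omega(\delta)}\pmod{\pi^2}$. Hence
\[
u_w:=\frac{\zeta^{e\omega(\delta)}-1}{\vartheta(\sigma_w)-1}\equiv1\pmod\pi.
\]
For $\ell\in Q$, let $t_\ell$ be the function on subsets $x\subset Q$ with value $\pi$ if $\ell\in x$ and $0$ otherwise. These functions generate a local $\cO$-algebra $R$ with basis $t_I=\prod_{\ell\in I}t_\ell$ for $I\subset Q$. Put $\fI=(t_\ell:\ell\in Q)$ and $\fa=\fI+\pi R$. The formula $\Theta(g)(x)=\vartheta(g)\psi_x(g)^e$ defines a character $\Theta:G_K\to R^\times$.

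Let $Y$ be the compact $R$-module receiving the universal continuous $\Theta$-cocycle $g\mapsto[g]$ unramified outside $S\cup Q$. Thus $[gh]=[g]+\Theta(g)[h]$. A \emph{local element} is a finite sum $\sum c_i[h_i]$, with $c_i\in\cO$ and all $h_i$ in one decomposition group $G_v$ above $S$, such that $\sum c_if(h_i)=0$ for every cocycle $f$ of $G_v$ with class in $H^1_f(K_v,\vartheta)$. Let $\overline Y$ be the quotient of $Y$ by the submodule generated by the local elements.

Let $Y_0$ and $\overline Y_0$ be these modules for $Q=\emptyset$. They are finitely generated over $\cO$. The space $\Hom(\overline Y_0,E)$ consists of the cocycles with class in $H^1_f(K,\vartheta)$, so it has dimension $r(d_0)+1$. Fix $s\ge0$ such that $\pi^s$ kills the torsion of $\overline Y_0$ for every $j$.

Fix finitely many elements of $G_K$ whose symbols generate $Y_0$. Add to them the elements $\sigma_{(\ell_0,\delta)}$ for $\delta\in\Delta$ and one reference prime $\ell_0$ in each class. Call the resulting list $(g_i)$. Its length is bounded independently of $Q$.

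\begin{lemma}\label{lem:module}
\textup{(i)} The $[g_i]$ and the $[\iota_w]$ generate $Y$.

\textup{(ii)} If $\ell,\ell'$ lie in the same class, then $[\sigma_{(\ell,\delta)}]\equiv[\sigma_{(\ell',\delta)}]\pmod{\fa Y}$.

\textup{(iii)} If $\sum_wc_w[\iota_w]\in\fa Y$, then all $c_w$ lie in $\fa$.
\end{lemma}
\begin{proof}
We have $Y/(\fI Y+\sum R[\iota_w])=Y_0$, so (i) follows from Nakayama's lemma. Since $\Theta\equiv1\pmod\fa$ on $G_L$, the map $G_L\to Y/\fa Y$ is a homomorphism. It factors through $\cM_Q$, and (ii) follows from (H1). For (iii), take a generator of a prime of $\cO_{L,S}$ above $w$ and view its Kummer character as a class in $H^1(L,(\cO/\pi)(\vartheta))$. As $w$ splits completely in $L$, its corestriction to $K$ takes a unit value on $\iota_w$ and vanishes on the other $\iota_{w'}$.
\end{proof}

By (i) and (ii), we can write
\begin{equation}\label{eqn:rowQ}
u_w[\sigma_w]=\sum_iC_{wi}[g_i]+\sum_{w'}N_{ww'}[\iota_{w'}],\qquad C_{wi}\in R,\quad N_{ww'}\in\fa.
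\end{equation}
Take a basis of the relations among the $[g_i]$ in $\overline Y_0$, and lift it to relations
\begin{equation}\label{eqn:rowS}
\sum_iP_{hi}[g_i]+\sum_wB_{hw}[\iota_w]=0\qquad\text{in }\overline Y.
\end{equation}
We allow one further relation of this form with all $P_{hi}\in\fI$. For $x\subset Q$, let $P_x,B_x,C_x,N_x$ be the matrices obtained by evaluating at $x$ and keeping only the indices $w$ above $x$. Put
\begin{equation}\label{eqn:matrix}
M(x)=P_x+B_x(1-N_x)^{-1}C_x.
\end{equation}
This is a matrix over $\cO$ whose size is bounded independently of $Q$, and $M(\emptyset)$ is a presentation matrix of $\overline Y_0$. Given an integer $\mu>s$, we call $x$ \emph{close} if it is balanced and $M_j(x)\equiv M_j(\emptyset)\pmod{\pi^\mu}$ for all $j$.

\begin{proposition}\label{prop:close}
\textup{(i)} If $x$ is close, then $r_j(d_x)=r_j(d_0)$ and $\rank M_j(x)=\rank M_j(\emptyset)$ for all $j$.

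\textup{(ii)} There are positive integers $m,m'$, depending on $\mu$ but not on $Q$ or the choices in \eqref{eqn:rowQ} and \eqref{eqn:rowS}, with the following property. Given $m'$ disjoint subsets of $Q$ such that each class meets all of them in the same number of elements, some $m$ of them have a close union.
\end{proposition}
\begin{proof}
(i) Let $f$ be a cocycle with class in $H^1_f(K,\vartheta\psi_x^e)$. Since $\psi_x$ is trivial above $S$, it kills the local elements. At each $w$ above $Q$ it is locally a coboundary. So $f(\iota_w)=0$ if $w$ is not above $x$, and $f(\iota_w)=u_wf(\sigma_w)$ if it is. By \eqref{eqn:rowQ}, $f$ is determined by the vector $(f(g_i))_i$, and by \eqref{eqn:rowS} this vector lies in $\ker M(x)$. The nonzero elementary divisors of $M(\emptyset)$ divide $\pi^s$, so $\rank M(x)\ge\rank M(\emptyset)$. Thus
\[
r_j(d_x)+1\le\dim\ker M_j(x)\le\dim\ker M_j(\emptyset)=r_j(d_0)+1.
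\]
Since $d_x\in\cD$, the minimality of $d_0$ forces equality throughout.

(ii) We have $N_x\equiv0\pmod\pi$. Expanding $(1-N_x)^{-1}$ shows that, modulo $\pi^\mu$, each $M_j(x)$ is a polynomial of degree at most $2\mu$ in the indicator functions of the conditions $\ell\in x$. For $I\subset\{1,\dots,m'\}$, let $x_I$ be the corresponding union. Then
\[
\bigl(M_j(x_I)-M_j(\emptyset)\bigr)_j\equiv\sum_{I'\subset I,\ 1\le|I'|\le2\mu}c_{I'}\pmod{\pi^\mu},
\]
where the $c_{I'}$ lie in a group of bounded order killed by $p^\mu$. Put $m=(2\mu)!\,p^\mu$. If $m'$ is large, Ramsey's theorem gives a set $I$ of size $m$ on whose subsets $c_{I'}$ depends only on $|I'|$. The sum then vanishes, because $p^\mu$ divides $\binom mi$ for $1\le i\le2\mu$. Finally, $x_I$ is balanced because $p\mid m$.
\end{proof}

\section{Lowering the Selmer rank}\label{sec:lower}

\begin{proposition}\label{prop:rank}
We have $r_j(d_0)\le1$ for all $j$.
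\end{proposition}

Suppose that $r_j(d_0)\ge2$ for some $j$. We fix this $j$ and omit it from the notation.

\subsection{Two Selmer classes}
A rational prime brings in all of its conjugate Frobenius elements. We therefore need to separate two Selmer classes on a whole $\Gamma$-orbit. This is possible because $K/\bQ$ is totally ramified at $p$.

\begin{lemma}\label{lem:multone}
Let $U$ be a simple $\bF_p[\Gamma]$-module. Each character $\eta$ of $A$ occurs at most once in $U\otimes\overline\bF_p$.
\end{lemma}
\begin{proof}
Replace $\Gamma$ and $A$ by their images in $\mathrm{Aut}(U)$. These have order prime to $p$, since the Sylow $p$-subgroup of $\Gamma$ is normal. An inertia group at $p$ is then a cyclic group $\langle\gamma\rangle$, and $\Gamma=A\langle\gamma\rangle$. Suppose that $\eta$ occurs, and let $\gamma_1$ generate its stabilizer in $\langle\gamma\rangle$. All characters of $A$ that occur are conjugate to $\eta$ under $\langle\gamma\rangle\times\mathrm{Aut}(\overline\bF_p)$, so $\gamma_1$ fixes them. Thus $\gamma_1$ commutes with $A$ and is central. A Frobenius element at $p$ conjugates it to $\gamma_1^p$, so $\gamma_1^{p-1}=1$ and $\gamma_1$ acts on $U$ by a scalar. Hence $A\langle\gamma_1\rangle$ acts on the $\eta$-eigenspace through a single character. The induction of this character to $\Gamma$ is irreducible, and its multiplicity in $U\otimes\overline\bF_p$ equals that of $\eta$. It is at most one because $\mathrm{End}_\Gamma(U)$ is a finite field.
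\end{proof}

Put $\varpi_0=\pi/\varpi\in\cO$.

\begin{lemma}\label{lem:ab}
There are cocycles $a:G_K\to\cO(\vartheta)$ and $b:G_K\to\cO(\vartheta^{-1}\varepsilon)$, whose classes lie in $H^1_f$ and whose values on $G_L$ are divisible by $\varpi_0$, and types $\nu_1,\nu_2,\nu_3$, with the following property. The homomorphisms $\bar a,\bar b:\cM\to\bF$ induced by $a/\varpi_0$ and $b/\varpi_0$ satisfy
\[
\bar a(\Gamma\nu_2)=\bar b(\Gamma\nu_1)=\bar b(\Gamma\nu_2)=0,\qquad \bar a(\nu_1)\ne0,\qquad\bar b(\nu_3)\ne0.
\]
\end{lemma}
\begin{proof}
Let $\Gamma'$ be a complement to the Sylow $p$-subgroup of $\Gamma$, so that $\Gamma=A\Gamma'$. By \eqref{eqn:equiv} and semisimplicity, there is a type $\nu_2$ on which $\Gamma'$ acts through $\omega$. Lift it to $\tilde\nu\in G_L$. Then $\vartheta(\tilde\nu)-1$ is $\pi$ times a unit. Let $\Lambda$ be the module of cocycles $f$ with class in $H^1_f(K,\vartheta)$ such that $f(\tilde\nu)=0$ and $f(G_L)\subset\cO$. We will use the identity
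\begin{equation}\label{eqn:conj}
f(g\sigma g^{-1})=\vartheta(g)f(\sigma)+(1-\vartheta(\sigma))f(g).
\end{equation}

We claim that $\varpi_0f$ is integral on $G_K$ for every $f\in\Lambda$. If not, we can scale $f$ so that it is integral on $G_K$, nonzero modulo $\varpi$, and divisible by $\pi$ on $G_L$. Then $f$ modulo $\pi$ is a cocycle of $A$. Let $\bar\vartheta$ be the reduction of $\vartheta$ modulo $\varpi$.

Suppose that $\bar\vartheta=1$. On a decomposition group above $d_0$ we have $f=(\vartheta-1)y$ with $y\in E$. The inertia group lies in $G_L$ and has image $\mu_p$ under $\vartheta$, so $y\in\cO$. Thus $f\equiv0\pmod\varpi$ on the decomposition group. These groups cover $A$ by the definition of $\cD$, which is a contradiction.

Suppose that $\bar\vartheta\ne1$. Then $H^1(A,(\cO/\pi)(\vartheta))=0$ as $A$ is abelian. So $f=(\vartheta-1)y+\pi f_1$ with $y$ a unit and $f_1$ an integral cocycle. Since $f(\tilde\nu)=0$, the value $f_1(\tilde\nu)$ is a unit. By \eqref{eqn:conj}, $f_1$ induces an $A$-equivariant map $\cM\to\bF(\bar\vartheta)$. But $A\cap\Gamma'$ fixes $\nu_2$ and acts nontrivially on $\bF(\bar\vartheta)$. This proves the claim.

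Hence $\Lambda$ is free of rank $r(d_0)\ge2$. By the claim and \eqref{eqn:conj}, reduction on $G_L$ gives an embedding $f\mapsto\bar f$ of $\Lambda/\varpi\Lambda$ into $\Hom_A(\cM,\bF(\bar\vartheta))$. Let $\cM'$ be the largest $\Gamma$-submodule of $\cM$ killed by all $\bar f$. It contains $\nu_2$, since $\Gamma=A\Gamma'$. Let $U$ be a simple submodule of $\cM/\cM'$. Some $\bar f$ is nonzero on $U$, and by Lemma \ref{lem:multone} some $\bar f'\ne0$ vanishes on $U$. Put $a=\varpi_0f$ and $b(g)=\varpi_0f'(cgc^{-1})$. Choose $\nu_1\in\cM$ above $U$ with $\bar a(\nu_1)\neq0$, and $\nu_3\in\cM$ with $\bar b(\nu_3)\ne0$. Adding multiples of $\nu_2$ makes them types.
\end{proof}

The dual class $b$ supplies the further relation allowed in \eqref{eqn:rowS}.

\begin{lemma}\label{lem:rec}
For every homogeneous $Q$, there is a relation $\sum_iP_{0i}[g_i]+\sum_wB_{0w}[\iota_w]=0$ in $\overline Y$ with $P_{0i}\in\fI$ and $B_{0w}\equiv\omega(\delta)^{-1}b(\sigma_w)\pmod\fa$ for $w=(\ell,\delta)$.
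\end{lemma}
\begin{proof}
A homomorphism $\overline Y/\fI\overline Y\to E/\cO$ is a cocycle $f$ with values in $(E/\cO)(\vartheta)$ that kills the local elements. For $v$ above $S$, the quotient of the universal $\cO$-module for $G_v$ by the local elements is free. So $f|_{G_v}$ lifts to a cocycle with class in $H^1_f(K_v,\vartheta)$, and $\inv_v(f\cup b)=0$. The invariants outside $S\cup Q$ also vanish. At $w$ above $Q$ the class $b$ is unramified, so up to a sign independent of $w$,
\[
\inv_w(f\cup b)=k_w^{-1}b(\sigma_w)f(\iota_w).
\]
Here $k_w\in\bZ_p(1)\cong\bZ_p$ is the image of $\iota_w$ under the tame character, and $k_w\equiv\omega(\delta)\pmod p$. The invariants add up to zero for every $f$. Hence $\sum_wk_w^{-1}b(\sigma_w)[\iota_w]\in\fI\overline Y$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rank}}
The powers of $\omega$ form a basis of the $\bF$-valued functions on $\Delta$. So we can fix $n\ge s+4$ such that
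\begin{equation}\label{eqn:kappa}
\kappa:=\sum_{\delta\in\Delta}\omega(\delta)^{n-3}\,\bar b(\delta\nu_3)\,\bar a(\delta\nu_1)\ne0.
\end{equation}
Take $\mu=n-2$, and let $m,m'$ be as in Proposition \ref{prop:close}. Let $T$ be a large integer. The constants below do not depend on $T$.

\medskip\noindent\emph{Step 1: the primes.}
By Lemma \ref{lem:homog}, there is a homogeneous set $Q'=X_1\sqcup\dots\sqcup X_{n-1}$ with $|X_i|=T$, in which $X_1$ is a class of type $\nu_1$ and $X_2\cup\dots\cup X_{n-1}$ is a class of type $\nu_2$. Let $Y'$ be the module $Y$ for $Q'$. Choose an open normal subgroup $H$ of $G_\bQ$ inside $G_L$, with fixed field unramified outside $S\cup Q'$, such that $[h]\in\pi^nY'$ for all $h\in H$.

For $z\in X':=X_1\times\dots\times X_{n-1}$, define the iterated commutator
\[
h_z=(\iota_{z_{n-1}},(\dots,(\iota_{z_2},\iota_{z_1})\dots))\in G_L,\qquad (g,h)=ghg^{-1}h^{-1}.
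\]
We have $[(g,h)]=(\Theta(g)-1)[h]-(\Theta(h)-1)[g]$. With $\lambda_\delta=(\zeta^{e\omega(\delta)}-1)/\pi\equiv e\omega(\delta)\pmod\pi$, this gives
\begin{equation}\label{eqn:comm}
[\delta h_z\delta^{-1}]=\lambda_\delta^{n-2}\,t_{z_3}\cdots t_{z_{n-1}}\bigl(t_{z_2}[\iota_{(z_1,\delta)}]-t_{z_1}[\iota_{(z_2,\delta)}]\bigr).
\end{equation}

We now build a third class, of type $\nu_3$. The Frobenius elements prescribed by \eqref{eqn:rule} all have the same image in $\cM_{Q'}$. Lift this image to $\sigma_*\in G_L$, and fix an ordering of $X'$. For each function $\phi:X'\to\{0,1\}$ in turn, choose a prime $\ell$ satisfying \eqref{eqn:rule} and
\begin{equation}\label{eqn:Frob}
\sigma_\ell\equiv\sigma_*\prod_{z\in X'}h_z^{\phi(z)}\pmod H,
\end{equation}
and write $\phi=\phi_\ell$. The two requirements are compatible. Indeed, the right-hand side has the correct image in $\cM_{Q'}$, and multiplying it by inertia elements at earlier primes of the third class does not change it modulo $H$. So $\ell$ exists by Chebotarev's theorem.

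Let $X_n$ consist of those new primes that have the most frequent colour. Then $Q=Q'\cup X_n$ is homogeneous, the functions $\phi_\ell$ for $\ell\in X_n$ are distinct, and
\begin{equation}\label{eqn:many}
|X_n|\ge2^{T^{n-1}}/c_0.
\end{equation}

\medskip\noindent\emph{Step 2: the matrices.}
Let $\ell_0\in X_n$ be the reference prime, and let $\fb\subset R$ be the ideal generated by $\pi^n$ and the $t_\ell$ for $\ell\in X_n$. The kernel of $Y\to Y'/\pi^nY'$ is generated by $\fb Y$ and the $[\iota_{w'}]$ with $w'$ above $X_n$. For $w=(\ell,\delta)$ with $\ell\in X_n$, it follows from \eqref{eqn:Frob} that
\begin{equation}\label{eqn:lastrow}
[\sigma_w]\equiv[\sigma_{(\ell_0,\delta)}]+\Theta(\delta\sigma_*\delta^{-1})\sum_{z\in X'}(\phi_\ell-\phi_{\ell_0})(z)\,[\delta h_z\delta^{-1}]+\sum_{w'\mid X_n}c_{w'}[\iota_{w'}]\pmod{\fb Y}
\end{equation}
for some $c_{w'}\in R$. By Lemma \ref{lem:module} (ii) and (iii), all $c_{w'}$ lie in $\fa$. We use \eqref{eqn:lastrow} and \eqref{eqn:comm} to define the rows \eqref{eqn:rowQ} above $X_n$, writing the error term with coefficients in $\fb$. We also include the relation of Lemma \ref{lem:rec} in \eqref{eqn:rowS}. All other choices, including those for the other characters, are arbitrary.

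Let $\mathbf a=(a(g_i))_i\in\ker M(\emptyset)$, and let $\Phi(x)$ be the coordinate of $M(x)\mathbf a$ in the added row. We claim that
\begin{equation}\label{eqn:vanish}
\Phi(x)\equiv0\pmod{\pi^n}\qquad\text{if $x$ is close.}
\end{equation}
The added row of $M(\emptyset)$ is zero. Without using that row, put $M(\emptyset)$ in the form $\left(\begin{smallmatrix}D&0\\0&0\end{smallmatrix}\right)$, where $D$ is square and $\pi^sD^{-1}$ is integral. Then $\mathbf a$ is supported in the second block. In the same bases, $M(x)=\left(\begin{smallmatrix}D'&M_{12}\\M_{21}&M_{22}\end{smallmatrix}\right)$ with $M_{12},M_{21}\equiv0\pmod{\pi^\mu}$ and $\pi^sD'^{-1}$ integral. The ranks agree by Proposition \ref{prop:close} (i). So $M_{22}=M_{21}D'^{-1}M_{12}$ is divisible by $\pi^{2\mu-s}$, and $2\mu-s\ge n$.

\medskip\noindent\emph{Step 3: a dense family of close sets.}
Choose uniformly at random $m'$ disjoint sets, each consisting of one prime from every $X_i$. Some $m$ of them have a close union. By symmetry, a proportion at least $c_1=\binom{m'}m^{-1}$ of the sets with exactly $m$ primes in every $X_i$ are close. Hence there is a set $y$ with $m-1$ primes in every $X_i$ such that $x=y\cup\{x_1,\dots,x_n\}$ is close for a proportion at least $c_1$ of the points
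\[
(x_1,\dots,x_n)\in\mathcal X:=\prod_{i=1}^n(X_i\setminus y).
\]

Label the rows and columns above $x_i$ by the pairs $(i,\delta)$. Every entry of $P_x,B_x,C_x,N_x$ is now a function on $\mathcal X$. It is a sum of terms $c_I\pi^{|I|}$ over $I\subset x$, where $c_I\in\cO$ depends only on $I$ and on the row and column of the original matrix. Call a term \emph{full} if each of $x_1,\dots,x_n$ belongs to $I$ or is the prime below its row or column. Counting the elements of $I$, we see that the full terms are divisible
\begin{itemize}
\item by $\pi^n$ in $P_x$, and by $\pi^{n-1}$ in $B_x$ and $C_x$;
\item by $\pi^{n-2}$ in $N_x$, and by $\pi^{n-1}$ unless the row and column lie above two different $x_i$.
\end{itemize}
The remaining terms of an entry can be grouped into $n$ functions, the $i$-th of which does not depend on $x_i$.

Partition $\mathcal X$ according to the values modulo $\pi^n$ of all these functions, for all entries and all $k$ characters. The number of cells is bounded. Each cell is a cylinder intersection in the sense of \cite{BNS}. That is, it has the form $\cC_1\cap\dots\cap\cC_n$, where membership in $\cC_i$ does not depend on $x_i$. On each cell all the matrices $M_j(x)$ are constant modulo $\pi^\mu$. So there is a cell $\cC$ that consists of close points and satisfies $|\cC|\ge2c_2|\mathcal X|$, for a constant $c_2>0$.

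\medskip\noindent\emph{Step 4: the leading term.}
On $\cC$, regard the full terms as a perturbation of matrices that are constant modulo $\pi^n$, and expand \eqref{eqn:matrix}. Products of two full terms vanish modulo $\pi^n$, since $n\ge4$. Denoting full parts by a star, we obtain
\[
\Phi(x)\equiv\text{constant}+P_0^*\mathbf a+B_0^*\mathbf u+\mathbf vC^*\mathbf a+\mathbf vN^*\mathbf u\pmod{\pi^n}.
\]
Here $\mathbf u=(1-N)^{-1}C\mathbf a$ and $\mathbf v=B_0(1-N)^{-1}$ are formed from the constant matrices. By \eqref{eqn:rowQ} and Lemma \ref{lem:rec},
\[
\mathbf u_w\equiv a(\sigma_w),\qquad \mathbf v_w\equiv\omega(\delta)^{-1}b(\sigma_w)\pmod\pi.
\]
In particular, $\mathbf u$ and $\mathbf v$ are divisible by $\varpi_0$. So among the four starred terms, only $\mathbf vN^*\mathbf u$ survives modulo $\pi^{n-1}\varpi_0=\pi^{n-2}\varpi_0^2\varpi$. In it, only entries whose row and column lie above two different $x_i$ contribute. By Lemma \ref{lem:ab}, the row must lie above $x_n$ and the column above $x_1$.

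In such an entry, a full term coming from $\fb$ is divisible by $\pi^{n-1}$, because it is divisible by $\pi^n$ or its set $I$ contains $x_2,\dots,x_{n-1}$ and a prime of $X_n$. By \eqref{eqn:lastrow} and \eqref{eqn:comm}, we get
\[
N^*_{(n,\delta),(1,\delta')}\equiv
\begin{cases}
(\lambda_\delta\pi)^{n-2}(\phi_{x_n}-\phi_{\ell_0})(x_1,\dots,x_{n-1})&\text{if }\delta=\delta',\\
0&\text{otherwise}
\end{cases}
\pmod{\pi^{n-1}}.
\]
Together with \eqref{eqn:vanish}, this shows that $e^{n-2}\kappa\cdot(\phi_{x_n}-\phi_{\ell_0})(x_1,\dots,x_{n-1})\in\bF$ is constant on $\cC$. Since $\kappa\ne0$, the restriction of $\phi_\ell$ to the fibre $\cC(\ell)=\{z\in X':(z,\ell)\in\cC\}$ is determined by that fibre.

\medskip\noindent\emph{Step 5: counting.}
The fibre $\cC(\ell)$ is the intersection of a fixed subset of $X'$ with $n-1$ sets, each independent of one coordinate. So there are at most $2^{(n-1)T^{n-2}}$ possible fibres. For at least $c_2(|X_n|-m)$ primes $\ell\in X_n$, the fibre has at least $c_2(T-m)^{n-1}$ elements. The functions $\phi_\ell$ are distinct, so
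\[
c_2(|X_n|-m)\le2^{(n-1)T^{n-2}}\cdot2^{\,T^{n-1}-c_2(T-m)^{n-1}}.
\]
This contradicts \eqref{eqn:many} when $T$ is large. \qed

\subsection{Proof of Theorem \ref{thm:Selmer}}
Take $\mu=s+1$, and consider sequences of prime elements built by \eqref{eqn:rule} with a single class of some fixed type. Call a nonempty set $x$ of primes \emph{good} if $d_x\in\cD$ and $r_j(d_x)\le1$ for all $j$. A sequence of length $c_0m'$ contains $m'$ elements of one colour. By Lemma \ref{lem:homog} and Propositions \ref{prop:close} and \ref{prop:rank}, it contains a good subset.

Hence there is a longest sequence, possibly empty, with no good subset. Let $Q$ be its set of primes. By Chebotarev's theorem, the primes $\ell$ that can extend it have positive density. For each such $\ell$, there is $x\subset Q$ such that $x\cup\{\ell\}$ is good. The resulting integers $d_x\ell\le d_Q\ell$ are distinct, and $\gg X/\log X$ of them are at most $X$. \qed

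\section{Twists of Fermat curves and Hyperelliptic curves}\label{sec:Fermat}

\subsection{Proofs of Theorems \ref{main:Fermat} and \ref{main:hyper}}
Let $J$ be the Jacobian of $y^p=x^r(d_1-x)^s$ or of $y^2=x^p+A$. It has dimension $(p-1)/2$, and the action of $\mu_p$ on the curve gives it complex multiplication by $\bZ[\zeta]$ over $K$. By the theory of complex multiplication (see \cite{Wei} for these curves), there is a unitary Hecke character $\chi$ with infinite components $(z/|z|)^{\pm1}$ such that
\[
V_pJ\otimes E\cong\mathrm{Ind}_K^\bQ\,\widehat\chi,\qquad L(s,J)=L(s-\half,\chi).
\]
The Weil pairing shows that $\chi$ is conjugate self-dual. Its restriction to $\bA_F^\times$ is nontrivial at infinity, so it equals $\epsilon_{K/F}$. Thus $\chi$ is admissible. If $r(\chi)=0$, then $H^1_f(\bQ,V_pJ)=0$ and $J(\bQ)$ is finite.

Replacing $d_1$ by $d_1d$ twists the curve by the class of $d^{\pm(r+s)}$ in $H^1(\bQ,\mu_p)$. Replacing $A$ by $Ad^2$ twists it by the class of $d^{\pm2}$. In both cases $\chi$ is multiplied by $\psi_d^e$ for a fixed $e$ prime to $p$. The twists found in the proof of Theorem \ref{main:main} and Corollary \ref{main:single} have nonzero central value and vanishing Selmer group. This gives Theorem \ref{main:Fermat} (1) and Theorem \ref{main:hyper}.

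For Theorem \ref{main:Fermat} (2), apply Theorem \ref{main:main} to the characters of all $J^{(d_1)}_{r,s,t}$ with root number $+1$, and require $d$ to be a local $p$-th power at the primes dividing $pd_1$. By Lemma \ref{lem:sign}, no root number changes. \qed

\subsection{A twist with vanishing central value}

\begin{proposition}\label{prop:counter}
Let $p=7$ and $d=4^7-3^7=14197$. The Hecke character of $J=J_{1,1,5}^{(d)}$ satisfies the hypotheses of \cite[Theorem 1.1]{JKP}, but $L(1,J)=0$.
\end{proposition}
\begin{proof}
The order of $2$ modulo $7$ is odd, so the prime above $2$ splits in $K/F$. The number $4/3$ has order $7$ modulo every prime factor of $d$, so these primes are $1$ modulo $7$. Moreover,
\[
r^rs^s(t-p)^td^{r+s}=-32d^2\equiv31\pmod{49},\qquad 31^6\equiv1\pmod{49}.
\]
Thus $d$ satisfies conditions (1)--(3) in the proof of \cite[Theorem 5.4]{JKP}. By \cite[Lemma 5.1, Corollary 5.2, Lemma 5.3]{JKP}, the four local conditions hold and the root number is $+1$.

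The curve $y^7=x(d-x)$ has good reduction at $3$. Its rational points $(4^7,-12)$ and $(d,0)$ are distinct and congruent modulo $3$. Their difference is a nonzero point in the kernel of reduction on $J(\bQ_3)$, which is torsion-free. Hence $J(\bQ)$ is infinite. Since $[F:\bQ]=3$ is odd, \cite[Theorem 2.1]{DT} says that $J(F)$ is finite if $L(1,J/F)\ne0$. As $L(s,J/F)=L(s,J)^3$, we conclude that $L(1,J)=0$.
\end{proof}

We remark that the proof of \cite[Proposition 3.3]{JKP} treats the character as trivial on the units at a split prime $v=w\bar w$ of the conductor. On the norm one group $\{(u,u^{-1})\}$, however, it is given by the ramified component $\chi_w$.

\end{document}
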